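\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\HH{\mathbb{H}}
\def\P{\mathsf{P}}
\def\E{\mathsf{E}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cW{\mathcal{W}}
\def\eps{\epsilon}
\def\p{\varphi}
\def\uD{\underline{D}}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{A capacity criterion for Brownian flows on $\RR$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
Let $C$ be any measurable covariance on $\RR$ with $C(x,x)=1$. We prove that the SDE driven by a white noise of covariance $C$ has a unique flow solution, which is then a Wiener flow of maps, if and only if the diagonal $\{v=0\}$ has zero capacity for the energy
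$$\iint \phi^2+(\partial_u\phi)^2+\frac{1-C}{1+C}(u-v,u+v)\,(\partial_v\phi)^2\,du\,dv .$$
For coefficients of finite quadratic variation this becomes an explicit integral test. When $C(x,x)\le1$, the two-point martingale problem is well posed exactly when a related energy has no Lavrentiev gap. We also obtain pathwise uniqueness for non-degenerate one-dimensional SDEs under an Osgood condition on the $L^2$ modulus of continuity of the coefficient.

\section{Introduction}
This paper determines the measurable unit vector fields $\sigma$ for which the equation on $\RR$
\begin{equation}\label{sde}
dX_t=\sigma(X_t)\cdot dW_t
\end{equation}
generates only one stochastic flow. Here $W$ is a finite or countable family of independent Brownian motions. Each solution is a Brownian motion, and the question depends only on the covariance $C(x,y)=\sigma(x)\cdot\sigma(y)$.

Le Jan and Raimond \cite{LJR14} treated $\sigma=(1_{\{x>0\}},1_{\{x<0\}})$. They found a unique flow, which is coalescing and is a function of $W$. Tanaka's equation, $\sigma=\sgn$, has infinitely many flows \cite{LJR06}. Pathwise uniqueness for $\sigma=(\sgn,\lambda)$ with $\lambda\ne0$ is due to Prokaj \cite{Prokaj}. It was extended to $\sigma=(f,\lambda)$ with $f$ of finite variation in \cite{FIKP}, and of finite quadratic variation in \cite{BBO}. Metric graphs are studied in \cite{HR}, and isotropic covariances in \cite{LJR02,LJR04}. For one driving noise there are the sufficient conditions of \cite{YW,Nakao,LeGall,ES,CJ} and the counterexamples of \cite{Barlow}. The general criteria of \cite{VK,Ver} are stated through the solutions of parabolic equations rather than through the coefficient.

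Our criterion is necessary and sufficient, and requires no regularity. It can be read as follows. Two particles started together separate only if a flux of probability leaves the diagonal of the plane. This flux turns out to be the current through a medium whose conductivity is $1$ along the diagonal and $\kappa=(1-C)/(1+C)$ across it. Uniqueness means that the medium insulates the diagonal. The precise statement is a Dirichlet principle for two correlated Brownian motions (Proposition \ref{dirichlet}).

Several tools are borrowed. Passing from a non-divergence equation to a divergence equation by differentiating once is classical in the plane \cite[Chapter 12]{GT}. Perturbing the noise to detect strong solutions is an idea of Tsirelson and Warren, see \cite{Warren}. Gaps for degenerate quadratic energies were studied by Zhikov \cite{Zhikov}. The determinant estimate of Section \ref{sec:speed} is related to those of Serre \cite{Serre}.

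\section{Notation, definitions and results.}
\subsection{Notation}
\begin{itemize}
\item $I$ is at most countable, $\sigma=(e_i)_{i\in I}:\RR\to\ell^2(I)$ is Borel and $C(x,y)=\sigma(x)\cdot\sigma(y)$. Except in Theorem \ref{thm:speed} and its proof, $|\sigma|\le1$ and $\tau=\sqrt{1-|\sigma|^2}$. Changing $\sigma$ on a null set has no effect on what follows.
\item Points of the plane are written $(x,y)=(u-v,u+v)$, and $\HH=\{v>0\}$. Except in Section \ref{sec:speed}, the reference measure is $du\,dv$. The marginals of a measure are always those in $x$ and in $y$.
\item $\kappa=(1-C)/(1+C)\in[0,\infty]$, with the convention $\infty\cdot0=0$.
\item $f^\eps$ is the convolution of $f$ with $\eps^{-2}\varrho(\cdot/\eps)$, where $\varrho$ is a smooth even probability density supported in the unit disc. We write $f^{\eps\eps}=(f^\eps)^\eps$.
\item $\zeta$ is an exponential time of mean $2$, independent of everything else. $\Lambda$ is a finite constant which may change from line to line.
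\end{itemize}

\subsection{Definitions: flows and pairs}
Stochastic flows of kernels (SFK) and of mappings (SFM) are those of \cite{LJR04}; see also \cite[Section 2.2]{LJR14}. Let $K$ be a SFK and $W=(W^i)_{i\in I}$ a family of independent standard white noises. Suppose that the $\sigma$-fields generated by $(K,W)$ on disjoint time intervals are independent. Then $(K,W)$ solves the $(\frac12\Delta,C)$-SDE if, for $f\in C_0^2(\RR)$, $s<t$ and $x\in\RR$,
\begin{equation}\label{flow}
K_{s,t}f(x)=f(x)+\sum_i\int_s^tK_{s,r}(e_if')(x)\,W^i(dr)+\frac12\int_s^tK_{s,r}f''(x)\,dr .
\end{equation}
In \cite{LJR14} the noise is also required to be a function of $K$. This is automatic, by Lemma \ref{recover}. A solution is \emph{Wiener} if $K_{s,t}$ is measurable with respect to the increments of $W$ on $[s,t]$. Uniqueness is meant in law. A SFM $\p$ is \emph{coalescing} if any two trajectories $\p_{0,\cdot}(x)$ and $\p_{0,\cdot}(y)$ meet a.s.

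For a Borel function $c:\RR^2\to[-1,1]$, a \emph{$c$-pair} is a couple $(X,Y)$ of Brownian motions in a common filtration with $d\langle X,Y\rangle_t=c(X_t,Y_t)dt$. Thus $C$-pairs are the solutions of the two-point martingale problem. If $\sup|c|<1$, a $c$-pair exists for every initial law \cite[Theorem 2.6.1]{Krylov}.

\subsection{Definitions: capacity and energies}
For $\phi\in H^1(\HH)$ and a bounded interval $J$, set
$$\cE(\phi)=\iint_\HH\phi^2+(\partial_u\phi)^2+\kappa\,(\partial_v\phi)^2,$$
$$\Capa(J)=\inf\{\cE(\phi);\ \phi\in H^1(\HH),\ \phi(\cdot,0)\ge1\hbox{ a.e. on }J\}.$$
We say that \emph{the diagonal is polar} for $C$ if $\Capa(J)=0$ for all $J$.

A second energy is needed when $C(x,x)<1$. Put $A=1-\partial_u^2$ and $B=1-\partial_v^2$, and let $\|f\|_A^2=\iint_{\RR^2}f^2+(\partial_uf)^2$, with inner product $\langle\cdot,\cdot\rangle_A$. For a probability measure $m$ on $\RR$, set
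$$\chi=\tfrac12e^{-|\cdot|}*m\in H^1(\RR),\qquad w^0(u,v)=\chi(u)e^{-v}1_{\{v>0\}}.$$
Let $\cW$ be the space of functions $w$ such that $\|w\|_A<\infty$ and $\alpha=w+\partial_vw$ is a measure dominated, in absolute value, by an $L^2$ function plus a finite measure with absolutely continuous marginals. It contains $H^1(\RR^2)$ and $w^0$. For Borel $k:\RR^2\to[0,\infty]$, define
$$\cD_k(w)=\|w-w^0\|_A^2+\|\sqrt k\,\alpha\|_2^2,\qquad D_m(k)=\inf_{H^1(\RR^2)}\cD_k,\qquad \uD_m(k)=\inf_{\cW}\cD_k .$$
Here $\cD_k(w)=\infty$ unless $\sqrt k\,|\alpha|$ has a density in $L^2$. A strict inequality $\uD_m<D_m$ is called a \emph{Lavrentiev gap}.

\subsection{Statement of the main Theorems}
\begin{theorem}\label{thm:main}
Assume $C(x,x)=1$ a.e. The following are equivalent.
\begin{description}
\item[(i)] The $(\frac12\Delta,C)$-SDE has a unique solution.
\item[(ii)] It has a Wiener solution which is a SFM.
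\item[(iii)] Pathwise uniqueness holds for \eqref{sde} from every starting point.
\item[(iv)] The diagonal is polar for $C$.
\end{description}
\end{theorem}

\begin{corollary}\label{cor}
Assume $C(x,x)=1$ a.e.
\begin{description}
\item[(a)] Uniqueness for $C$ implies uniqueness for every covariance $C'$ with $C'(x,x)=1$ such that $\kappa'\le\Lambda\kappa$ on a strip $\{|v|<\delta\}$. This holds in particular if $C'\ge C$ pointwise.
\item[(b)] Uniqueness holds if $\int_0^\delta\big(\int_J\kappa\,du\big)^{-1}dv=\infty$ for all $\delta>0$ and all bounded intervals $J$.
\item[(c)] Uniqueness fails if $(1-C)^{-1}$ is integrable on $J\times J$ for some nonempty open interval $J$.
\end{description}
\end{corollary}

For $C(x,y)=b(x-y)$, parts (b) and (c) give back the familiar condition $\int_{0+}dr/(1-b(r))=\infty$.

\begin{theorem}\label{thm:test}
Assume $C(x,x)=1$ a.e., and $|\sigma(x)-\sigma(y)|^2\le\nu([x,y])$ for all $x\le y$, where $\nu$ is a Radon measure. The $(\frac12\Delta,C)$-SDE has a unique solution if and only if, for every $a\in\RR$,
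\begin{equation}\label{test}
\int_0^1\Big(\int_0^rv\,\big(1+C(a-v,a+v)\big)\,dv\Big)^{1/2}\frac{dr}{r^2}=\infty .
\end{equation}
This condition can fail only at points where $\sigma(a+)=-\sigma(a-)$.
\end{theorem}

\begin{example}
Let $\theta:\RR^+\to[0,\pi/2]$ be nondecreasing. Then $1+C(-v,v)=2\sin^2\theta(v)$ for the equation
$$dX_t=\sgn(X_t)\cos\theta(|X_t|)\,dW^1_t+\sin\theta(|X_t|)\,dW^2_t .$$
It has a unique flow solution if and only if $\int_0^1\theta(r)\,dr/r=\infty$. Tanaka's equation is $\theta=0$. The equation of \cite{LJR14} is $\theta=\pi/4$, up to a rotation of the noise.
\end{example}

\begin{theorem}\label{thm:coal}
Assume that $C(x,x)=1$ a.e., that the diagonal is polar, and that $\sigma$ has two distinct one-sided limits at some point. The unique solution is coalescing if and only if $\sigma$ is not a.e. equal to a periodic function.
\end{theorem}

\begin{theorem}\label{thm:kernel}
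Assume only $C(x,x)\le1$.
\begin{description}
\item[(i)] $C$-pairs are unique in law from every starting point if and only if $\uD_m(\kappa)=D_m(\kappa)$ for all $m$.
\item[(ii)] In that case the $(\frac12\Delta,C)$-SDE has a unique solution, and it is Wiener.
\item[(iii)] This is the case whenever the diagonal is polar for $C+\tau\otimes\tau$.
\end{description}
\end{theorem}

These statements contain Theorems 2.7 and 2.8 of \cite{LJR14}, and the uniqueness part of Theorem 2.9 there. When $C(x,x)<1$ on a set of positive measure, we do not prove that a gap produces a second \emph{flow}. We only prove that it produces a second $C$-pair.

The last result is a sufficient condition which allows a variable speed.

\begin{theorem}\label{thm:speed}
Let $|\sigma|$ be bounded between two positive constants. Assume that for some $\delta>0$, $C(x,y)\ge(\delta-1)|\sigma(x)||\sigma(y)|$ whenever $|x-y|\le\delta$. Assume also that for all $R>0$,
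$$\int_0^1\frac{dh}{\omega_R(h)}=\infty,\qquad\hbox{where }\ \omega_R(h)=\sup_{|r|\le h}\int_{-R}^R|\sigma(x+r)-\sigma(x)|^2dx .$$
Then pathwise uniqueness holds for \eqref{sde}.
\end{theorem}

In particular, a scalar coefficient bounded between positive constants need only be locally in the Besov space $B^{1/2}_{2,\infty}$. For bounded, non-degenerate, time-homogeneous coefficients without drift, Theorem \ref{thm:speed} contains the conditions of \cite{YW,Nakao,LeGall,ES}, the $H^{1/2}$ condition of \cite{CJ}, and the results of \cite{Prokaj,FIKP,BBO} for Brownian drivers. By Corollary \ref{cor}(c), its integral condition is necessary when $C(x,y)=b(x-y)$ with $b(0)=1$ and $b$ monotone near $0+$.

\section{General results.}
\subsection{Weak solutions and limits of pairs}
Let $Z$ be one more Brownian motion, independent of $W$, and consider
\begin{equation}\label{sde2}
dX_t=\sigma(X_t)\cdot dW_t+\tau(X_t)\,dZ_t .
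\end{equation}
The next two lemmas are standard; compare \cite{Cherny} for Lemma \ref{weak}(a).

\begin{lemma}\label{weak}
{\bf(a)} For every initial law, \eqref{sde2} has a weak solution, and the law of $(X,W,Z)$ is unique.

{\bf(b)} If $(X,Y)$ is a $C$-pair, then on an extension of the probability space $X$ and $Y$ solve \eqref{sde2}, driven by $(W,Z)$ and $(W,Z')$, with $W,Z,Z'$ independent.
\end{lemma}
\begin{proof}
Put $\tilde\sigma=(\sigma,\tau)$ and $\tilde W=(W,Z)$. Given independent Brownian motions $X$ and $W'$, the formula $\tilde W=W'+\int\tilde\sigma(X)(dX-\tilde\sigma(X)\cdot dW')$ defines a solution.

In any solution, $X$ is a Brownian motion. Let $h$ be deterministic, bounded and compactly supported. Under the density $\exp(\int h\cdot d\tilde W-\frac12\int|h|^2dt)$, $X$ acquires the bounded drift $h_t\cdot\tilde\sigma(X_t)$, so its law is given by Girsanov's theorem. These densities are total among square integrable functions of $\tilde W$, and (a) follows. Part (b) is the representation of a continuous martingale as a stochastic integral \cite[Theorem 8.2]{DZ}.
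\end{proof}

\begin{lemma}\label{limit}
Let $b=\Phi(C)$, with $\Phi$ continuous on $[-1,1]$.

{\bf(a)} If finite measures $\lambda_n$ converge narrowly to $\lambda$ and their marginals have uniformly integrable densities, then $b\lambda_n\to b\lambda$ narrowly. If a finite measure $\lambda$ has absolutely continuous marginals, then $\|(b\lambda)^\eps-b\lambda^\eps\|_1\to0$.

{\bf(b)} Let $(X^n,Y^n)$ be $c_n$-pairs whose initial laws converge, and assume $\E[|c_n-b|(X^n_\zeta,Y^n_\zeta)]\to0$. Then the sequence is tight and its limit points are $b$-pairs.
\end{lemma}
\begin{proof}
The claims are immediate when $b$ is continuous on $\RR^2$. By the theorems of Lusin and Tietze, there is an open set $O\subset\RR$ of arbitrarily small measure such that $b$ coincides, for $x,y\notin O$, with a continuous function having the same bound. The error made in replacing $b$ by this function is controlled by the marginal masses of $O$, which are uniformly small. In (b), this is because $X^n_\zeta$ and $Y^n_\zeta$ have densities at most $1/2$.
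\end{proof}

\subsection{A Dirichlet principle}
Let $(X,Y)$ be a $c$-pair with initial law $\mu_0$, and let $\mu$ be the law of $(X_\zeta,Y_\zeta)$. Set
$$p=\frac{1+c}2,\qquad q=\frac{1-c}2,\qquad k=\frac qp,\qquad\alpha=p\mu,\qquad\beta=q\mu .$$
In the coordinates $(u,v)$ the generator is $\frac12(p\,\partial_u^2+q\,\partial_v^2)$. It\^o's formula therefore gives, in the sense of distributions,
\begin{equation}\label{res}
A\alpha+B\beta=\mu_0 .
\end{equation}
When $X_0=Y_0$ has law $m$, we define
$$\Theta=\Theta(X,Y)=\frac12\int\P[X_\zeta\le z<Y_\zeta]\,m(dz).$$
Since $X_\zeta$ and $Y_\zeta$ have the density $\chi$, the quantity $\Theta$ is continuous under convergence in law of such pairs.

\begin{proposition}\label{dirichlet}
Let $(X,Y)$ be a $c$-pair with $X_0=Y_0$ of law $m$. The equation $w+\partial_vw=\alpha$ has a unique solution $w\in L^2$. It belongs to $\cW$, and
$$\uD_m(k)\le\cD_k(w)\le\Theta=\langle w^0,w^0-w\rangle_A .$$
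If $\sup|c|<1$, then $w\in H^1(\RR^2)$ and $D_m(k)=\cD_k(w)=\Theta$.
\end{proposition}
\begin{proof}
Let $\mu^d=\chi\otimes\delta_0$ be the law of $(X_\zeta,X_\zeta)$, so that $\mu_0=A\mu^d$ and $(1+\partial_v)w^0=\mu^d$. Define
\begin{equation}\label{Gamma}
\Gamma(x,y)=\tfrac12\big(\P[X_\zeta\le x,\,X_\zeta\le y]-\P[X_\zeta\le x,\,Y_\zeta\le y]\big).
\end{equation}
This function is nonnegative and Lipschitz. It is integrable because $\E[(X_\zeta-Y_\zeta)^2]<\infty$, and $\Theta=\int\Gamma(z,z)\,m(dz)$.

Since $A-B=-4\partial_x\partial_y$ and $dx\,dy=2\,du\,dv$, we have $\mu-\mu^d=(A-B)\Gamma$. Equation \eqref{res} reads $A(\mu-\mu^d)=(A-B)\beta$. Hence $(A-B)(A\Gamma-\beta)=0$. The Fourier transform of $A\Gamma-\beta$ is a continuous function, and the symbol of $A-B$ vanishes only on a null set. Therefore
$$\beta=A\Gamma,\qquad\alpha=\mu^d-B\Gamma .$$
It follows that $w=w^0-(1-\partial_v)\Gamma$ solves $w+\partial_vw=\alpha$. It is the only solution in $L^2$, since $1+\partial_v$ is injective there. Moreover
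\begin{align}
\|(w-w^0)^\eps\|_A^2+\iint\alpha^\eps\beta^\eps
&=\iint B\Gamma^\eps\,A\Gamma^\eps+\iint(\mu^d-B\Gamma)^\eps A\Gamma^\eps\label{energy}\\
&=\int\Gamma^{\eps\eps}d\mu_0\ \longrightarrow\ \Theta .\notag
\end{align}
By the Cauchy--Schwarz inequality, $\alpha^\eps\beta^\eps\ge((\sqrt{pq}\,\mu)^\eps)^2$. Also $\sqrt{pq}\,\mu=\sqrt k\,\alpha$. Thus $w\in\cW$ and $\cD_k(w)\le\Theta$. Next, $\langle w^0,(w^0-w)^{\eps\eps}\rangle_A=\int\Gamma^{\eps\eps}d\mu_0$, which gives the formula for $\Theta$.

If $\sup|c|<1$, the bound just proved shows that $\mu\in L^2$. Then $w\in H^1$, and \eqref{energy} gives $\cD_k(w)=\Theta$. Finally $\beta=A\Gamma$ implies
$$A(w-w^0)+(1-\partial_v)(k\alpha)=0 .$$
This is the Euler equation of the convex functional $\cD_k$ on $H^1$, so $w$ is a minimizer.
\end{proof}

For a solution of \eqref{sde2} with initial law $m$, set
$$F(z)=\P[X_\zeta\le z\,|\,X_0,W,\zeta],\qquad\Theta^W_m=\frac12\int\E[F(z)(1-F(z))]\,m(dz).$$
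We use the coupling of Yamada and Watanabe \cite{YW}: two weak solutions, sampled independently given their starting point and their driving noises, remain solutions in the joint filtration. With noises $(W,Z)$ and $(W,Z')$ this gives a $C$-pair, which we call the \emph{Wiener pair}. Its value of $\Theta$ is $\Theta^W_m$.

\begin{proposition}\label{bounds}
{\bf(a)} $\Theta^W_m\le D_m(\kappa)$.

{\bf(b)} There is a $C$-pair with $X_0=Y_0$ of law $m$ and $\Theta\ge D_m(\kappa)$.
\end{proposition}
\begin{proof}
(a) Let $0<\rho<1$ and $W^\rho=\rho W+\sqrt{1-\rho^2}\,W'$, where $W'$ is an independent copy of $W$. The coupling with noises $(W,Z)$ and $(W^\rho,Z')$ is a $\rho C$-pair. Put $\kappa_\rho=(1-\rho C)/(1+\rho C)$. Proposition \ref{dirichlet} gives
$$D_m(\kappa_\rho)=\frac12\int\E[F(z)(1-F^\rho(z))]\,m(dz),$$
where $F^\rho$ is $F$ evaluated at $W^\rho$. As $\rho\to1$, $F^\rho(z)\to F(z)$ in $L^2$, so the right side tends to $\Theta_m^W$. Since $\kappa_\rho\to\kappa$ and $\kappa_\rho\le1+\kappa$, dominated convergence gives $\limsup D_m(\kappa_\rho)\le D_m(\kappa)$.

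(b) Fix $\eps>0$. The minimizers for the weights $(\kappa\wedge M)+\eps$ are bounded in $H^1$, uniformly in $M$, because the minimal values are at most $\|w^0\|_A^2$. Let $w$ be a weak limit point as $M\to\infty$. For every $M_0$, lower semicontinuity gives $\cD_{\kappa\wedge M_0}(w)\le\lim_MD_m((\kappa\wedge M)+\eps)$. By monotone convergence, this limit is at least $D_m(\kappa)$.

We can thus choose $M_n\ge n$ such that $k_n=(\kappa\wedge M_n)+1/n$ satisfies $D_m(k_n)\ge D_m(\kappa)-1/n$. The functions $c_n=(1-k_n)/(1+k_n)$ satisfy $\sup|c_n|<1$ and converge uniformly to $C$. By Proposition \ref{dirichlet} and Lemma \ref{limit}(b), any limit point of $c_n$-pairs started from $X_0=Y_0$ of law $m$ has the required property.
\end{proof}

\subsection{Existence and uniqueness of flows}
We quote three facts from \cite[Propositions 2.5, 3.1 and 3.3]{LJR14}.
\begin{itemize}
\item The two-point motion of a solution is a $C$-pair.
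\item There is at most one Wiener solution, given by its chaos expansion.
\item Conditioning a solution on a subfamily of the $W^i$ gives a SFK which satisfies \eqref{flow} with the sum restricted to this subfamily.
\end{itemize}

Projecting $\sigma$ on the closed span of the vectors $\int h\sigma$, $h\in C_c^\infty(\RR)$, changes it only on a null set. We may therefore assume that this span is $\ell^2(I)$.

\begin{lemma}\label{recover}
If $(K,W)$ is a solution, then $W_{s,t}$ is measurable with respect to the $\sigma$-field generated by $K$ on $[s,t]$.
\end{lemma}
\begin{proof}
Take $h,f\in C^\infty_c(\RR)$ with $f'=1$ on the support of $h$. Set $\xi_{s,t}=\int h\,(K_{s,t}f-\E[K_{s,t}f])$. The one-point motion is Brownian and translations are continuous in $L^2(\RR;\ell^2)$. Hence $\int hK_{s,r}(f'\sigma)\to\int h\sigma$ in $L^2(\P)$ as $r-s\to0$. By \eqref{flow}, $\xi_{s,t}-(\int h\sigma)\cdot W_{s,t}$ is centered with variance $o(t-s)$. These errors are independent on disjoint intervals. Summing over finer and finer partitions of $[s,t]$ recovers $(\int h\sigma)\cdot W_{s,t}$.
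\end{proof}

\begin{proposition}\label{exist}
If $C(x,x)=1$ a.e., there is a solution which is a SFM $\p$ of nondecreasing maps, and
\begin{equation}\label{mod}
\E|\p_{s,t}(x)-\p_{s',t'}(x')|\le|x-x'|+|s-s'|^{1/2}+|t-t'|^{1/2}.
\end{equation}
If only $C(x,x)\le1$, there is a Wiener solution.
\end{proposition}
\begin{proof}
Add one coordinate to $\ell^2(I)$. Choose smooth unit vector fields $\sigma_n$, constant near $\pm\infty$ and with finitely many nonzero coordinates, converging to $(\sigma,0)$ in $L^2_{loc}$. They are obtained from step functions by joining consecutive values along the sphere. Let $\p^n$ be the associated flows of increasing homeomorphisms \cite{Kunita}. Trajectories are Brownian, and the distance between two of them is a martingale. So $\p^n$ satisfies \eqref{mod}.

Along a subsequence, $(W,(\p^n_{s,\cdot}(x))_{s,x\in\mathbb Q})$ converges in law. By \eqref{mod}, the limit extends to all real parameters, and all finite dimensional distributions converge. Stationarity, independence on disjoint intervals, monotonicity in $x$ and \eqref{mod} pass to the limit. The formula $\inf\{\p_{s,t}(y);\ y\in\mathbb Q,\ y>x\}$ defines a measurable modification. The continuity axioms of a SFM follow from \eqref{mod} and the Gaussian law of $\p_{s,t}(x)$.

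For $s<t<r$ and rational $y$, the inequality
$$(\p_{s,t}(x)-y)(\p_{s,r}(x)-\p_{t,r}(y))\ge0$$
also passes to the limit. So $\p_{s,r}(x)$ lies between the left and right limits of $\p_{t,r}$ at $\p_{s,t}(x)$. This point is independent of $\p_{t,r}$, which has no fixed discontinuity. The flow property follows.

Finally $X=\p_{s,\cdot}(x)$ is a Brownian motion in the joint filtration. Since $\sigma_n\to(\sigma,0)$ in $L^2_{loc}$, we get $d\langle X,W^i\rangle=e_i(X)dt$, as in Lemma \ref{limit}. Hence $X-\int\sigma(X)\cdot dW$ has zero quadratic variation, and It\^o's formula gives \eqref{flow}.

For the last claim, apply the first to $(\sigma,\tau)$ and condition on $W$.
\end{proof}

\begin{lemma}\label{unique}
If $C$-pairs are unique in law from every point of the diagonal, then the Wiener solution is the only solution.
\end{lemma}
\begin{proof}
If $K$ is a solution, so is $\bar K=\E[K|W]$. Their two-point motions from $(x,x)$ have the same law. Hence $K_{s,t}f(x)$ and its conditional expectation $\bar K_{s,t}f(x)$ have the same second moment, and they are equal.
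\end{proof}

\section{$C(x,x)=1$.}
In this section $|\sigma|=1$, so that \eqref{sde2} reduces to \eqref{sde}.

\subsection{The capacity}
Let $\cE_\delta$ denote the energy $\cE$ restricted to the strip $S_\delta=\{0<v<\delta\}$.

\begin{lemma}\label{cap}
{\bf(a)} If $\phi\in H^1(S_\delta)$, $\phi(\cdot,0)\ge1$ on $J$ and $\cE_\delta(\phi)\le\delta/4$, then $\Capa(J)\le4\cE_\delta(\phi)$.

{\bf(b)} $\sqrt{\Capa}$ is finitely subadditive.

{\bf(c)} If the diagonal is polar, then $D_m(\kappa)=0$ for all $m$. If $D_m(\kappa)=0$ for one $m$, then the diagonal is polar.
\end{lemma}
\begin{proof}
(a) For some $v_0\in\,]0,\delta[$ we have $\|\phi(\cdot,v_0)\|_{H^1(\RR)}\le1/2$, hence $|\phi(\cdot,v_0)|\le1/2$. Use the test function $(2\phi-1)^+1_{\{v<v_0\}}$.

(b) Add the positive parts of the test functions.

(c) Let $\chi_1\in C_c^\infty(J)$ be close to $\chi$ in $H^1(\RR)$. Let $\phi$ be a test function for $J$, truncated to take values in $[0,1]$. Then $w=\chi_1(u)e^{-v}(1-\phi)1_{\{v>0\}}$ belongs to $H^1(\RR^2)$, and $w+\partial_vw=-\chi_1e^{-v}\partial_v\phi$ on $\HH$. Hence
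$$\cD_\kappa(w)\le\|\chi-\chi_1\|^2_{H^1}+\Lambda(\chi_1)\,\cE(\phi),$$
which proves the first claim.

Conversely, for $w\in H^1(\RR^2)$ and $\alpha=w+\partial_vw$, set
$$\phi(u,v)=\chi(u)-e^vw(u,v)+e^{-v}w(u,-v)\qquad\hbox{on }S_1 .$$
Then $\phi(\cdot,0)=\chi$ and $\partial_v\phi=-e^v\alpha(u,v)-e^{-v}\alpha(u,-v)$. As $\kappa$ is even in $v$, we get $\cE_1(\phi)\le2e^2\cD_\kappa(w)$. The function $\chi$ is bounded below on every $J$, so (a) applies to a multiple of $\phi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
(iv)$\Rightarrow$(iii). Fix $x$, and take $m=\frac12(\delta_x+\gamma)$ with $\gamma$ the standard Gaussian law. Lemma \ref{cap}(c) and Proposition \ref{bounds}(a) give $\Theta^W_m=0$. So a.s., $F(z)\in\{0,1\}$ for a.e. $z$. On the event $\{X_0=x\}$, $X_t$ is therefore a function of $W$ for a.e. $t$, and for all $t$ by continuity. By Lemma \ref{weak}(a), every solution started at $x$ is this same function of $W$.

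(iii)$\Rightarrow$(iv). By Lemma \ref{weak}(b), every $C$-pair started at $(0,0)$ satisfies $X=Y$, hence $\Theta=0$. Proposition \ref{bounds}(b) gives $D_{\delta_0}(\kappa)=0$, and Lemma \ref{cap}(c) applies.

(iii)$\Rightarrow$(i). $C$-pairs started on the diagonal stay on it. Apply Lemma \ref{unique}.

(i)$\Rightarrow$(ii). The SFM of Proposition \ref{exist} must have the law of the Wiener solution.

(ii)$\Rightarrow$(iii). The solution $\p_{0,\cdot}(x)$ is a function of $W$. Apply Lemma \ref{weak}(a). \qed

\subsection{Proof of Corollary \ref{cor}}
Part (a) follows from Lemma \ref{cap}(a).

For (b), let $\eta\in C^\infty_c(J')$ satisfy $0\le\eta\le1$ and $\eta=1$ on $J$. Put $g(v)=M\wedge(\int_{J'}\kappa\,du)^{-1}$ on $[0,\delta]$ and $g=0$ beyond. The function $\phi=\eta(u)\int_v^\infty g\big/\int_0^\delta g$ satisfies
$$\cE(\phi)\le\delta\|\eta\|^2_{H^1}+\Big(\int_0^\delta g\Big)^{-1}.$$
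Let $M\to\infty$ and then $\delta\to0$. Note that the hypothesis is used only on a neighborhood $J'$ of $\bar J$.

For (c), choose a rectangle $\{u\in J',\ 0<v<\delta\}$ on which $1/\kappa$ is integrable. Every test function for $J'$ satisfies $|J'|\le\iint(|\phi|/\delta+|\partial_v\phi|)\le\Lambda\,\cE(\phi)^{1/2}$, where the integral is over this rectangle. \qed

\subsection{Proof of Theorem \ref{thm:test}}
The function $\sigma$ has one-sided limits, and we take it right continuous. Call $a$ \emph{antipodal} if $\sigma(a+)=-\sigma(a-)$. Such points are atoms of $\nu$ of mass at least $4$, so they form a locally finite set. At every other point \eqref{test} holds, because $1+C(a-v,a+v)$ has a positive limit as $v\to0$.

Let $J$ be a compact interval with no antipodal point. By compactness, $1+C$ is bounded below for $u$ in a neighborhood $J'$ of $J$ and $v$ small. There $\kappa\le\Lambda\nu([u-v,u+v])$, so $\int_{J'}\kappa\,du\le\Lambda v$. The proof of Corollary \ref{cor}(b) gives $\Capa(J)=0$.

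By Lemma \ref{cap}(b), it remains to consider one antipodal point, say $0$. We show that it has neighborhoods of arbitrarily small capacity if \eqref{test} holds, and that $\Capa([-1,1])>0$ otherwise. Set
$$p(u,v)=\tfrac14|\sigma(u-v)+\sigma(u+v)|^2=\tfrac12(1+C),\qquad N(r)^2=2\int_0^rv\,p(0,v)\,dv .$$
Condition \eqref{test} reads $\int_0^1N(r)r^{-2}dr=\infty$. Since $0$ is antipodal, we can fix $\delta\le1/4$ such that $N(r)\le r/8$ for $r\le\delta$, and $p\le1/2$ for $|u|<v\le\delta$. Let $\bar\nu$ be the image of $\nu$ under $z\mapsto|z|$. The triangle inequality gives
\begin{equation}\label{osc}
\big(\sqrt{p(u,v)}-\sqrt{p(0,v)}\,\big)^2\le\bar\nu([v-h,v+h])\qquad\hbox{for }|u|\le h<v .
\end{equation}

\emph{The integral diverges.} Define
$$G=\{v\le\delta;\ p(0,v)\ge4\bar\nu([v-N(v),v+N(v)])\},\qquad n(r)^2=2\int_0^rv\,p(0,v)1_G(v)\,dv .$$
For $v\in G$ and $|u|\le N(v)$, \eqref{osc} gives $\kappa\le1/p\le4/p(0,v)$. If $v\le r$ and $|v-z|\le N(v)$, then $v\le2z$, $z\le2r$ and $|v-z|\le N(r)$. Hence, by Fubini's theorem,
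$$N(r)^2-n(r)^2\le8\int_0^rv\,\bar\nu([v-N(v),v+N(v)])\,dv\le32\,N(r)\int_{]0,2r]}z\,\bar\nu(dz).$$
It follows that $\int_0^\delta(N-n)r^{-2}dr\le64\,\bar\nu(]0,2\delta])<\infty$, and so $\int_0^\delta n\,r^{-2}dr=\infty$.

Let $r(t)=\inf\{r;\ n(r)>t\}$ for $0<t<n(\delta)$. For any such $t_0$,
$$\int_0^{t_0}\frac{dt}{r(t)}\ge\int_0^\delta\frac{n(r)\wedge t_0}{r^2}\,dr=\infty .$$
So there is a Lipschitz function $f$ with values in $[0,1]$, equal to $1$ near $0$ and to $0$ on $[t_0,\infty[$, with $\int f'(t)^2r(t)dt$ as small as we wish. (Take $f'$ proportional to $1/r(t)$ on $[t_1,t_0]$, with $t_1$ small.)

Set $\phi=f(|u|\vee n(v))$ on $S_\delta$. Then
$$\iint\phi^2\le2t_0\delta,\qquad\iint(\partial_u\phi)^2\le2\int f'(t)^2r(t)\,dt .$$
Since $nn'=v\,p(0,v)1_G$ and $n\le N$,
$$\iint\kappa(\partial_v\phi)^2\le\int_G\frac{8\,n\,n'^2f'(n)^2}{p(0,v)}\,dv=8\int_0^\delta f'(n)^2\,v\,n'\,dv=8\int f'(t)^2r(t)\,dt .$$
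As $\phi=1$ near the origin, Lemma \ref{cap}(a) gives the claim.

\emph{The integral converges.} Now let $\bar N(r)=N(r\wedge\delta)$ and
$$n(v)=v^2+2v^2\int_v^\infty\bar N(r)\,r^{-3}dr .$$
Then $n'=2(n-\bar N)/v\in[0,2n/v]$. On $]0,\delta]$ we have $N\le n\le v/2$, and $\int_0^\delta n\,v^{-2}dv<\infty$. Let $\Omega=\{|u|<n(v),\ 0<v<\delta\}$. We claim that
\begin{equation}\label{cusp}
\iint_\Omega\frac{n'^2+1/\kappa}{n^2}<\infty .
\end{equation}
The first term is at most $8\int_0^\delta n\,v^{-2}dv$. On $\Omega$ we have $1/\kappa\le2p$. By \eqref{osc}, the second term is therefore at most
$$8\int_0^\delta\frac{p(0,v)}{n(v)}\,dv+8\int_0^\delta\frac{\bar\nu([v-n(v),v+n(v)])}{n(v)}\,dv .$$
The first integral is at most $\int_0^\delta N'(v)\,dv/v$, which is finite by an integration by parts. If $|v-z|\le n(v)$, then $z/2\le v\le2z$, so $n(z)/4\le n(v)\le4n(z)$. The second integral is thus at most $32\,\bar\nu(]0,2\delta])$. This proves \eqref{cusp}.

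Let $\phi$ be a test function for $[-1,1]$, and put $g(v)=\frac12\int_{-1}^1\phi(tn(v),v)\,dt$. By \eqref{cusp},
$$\int_0^\delta|g'|\le\iint_\Omega\frac{n'|\partial_u\phi|+|\partial_v\phi|}{2n}\le\Lambda\,\cE(\phi)^{1/2}.$$
Also $\min_{[\delta/2,\delta]}|g|\le\Lambda\|\phi\|_2$. Hence $\sup g\le\Lambda\,\cE(\phi)^{1/2}$, with $\Lambda$ independent of $\phi$.

It remains to see that $\sup g\ge1$. The function $\psi=(1-\phi)^+$ has zero trace on $[-1,1]$, and
$$\sup_{|u|\le v}\psi(u,v)^2\le\frac1v\int_{-v}^v\psi^2du+4v\int_{-v}^v(\partial_u\psi)^2du .$$
By Hardy's inequality in the variable $v$, the right side is integrable for $dv/v$ on $]0,\delta[$. So $\int_0^\delta((1-g)^+)^2dv/v<\infty$, which forces $\sup g\ge1$. Thus $\Capa([-1,1])\ge\Lambda^{-2}$. \qed

\subsection{Proof of Theorem \ref{thm:coal}}
If $h>0$ is a period, pathwise uniqueness gives $\p_{0,t}(h)=\p_{0,t}(0)+h$, and $\p$ is not coalescing. Suppose now that there is no period and that the jump is at $0$. Let $(X,Y)$ be the two-point motion started at $x<y$, and let $T$ be its meeting time.

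The nonnegative martingale $H=Y-X$ converges a.s. We show that $H_\infty=0$. The function
$$\psi(h)=\E[1\wedge|\p_{0,1}(h)-\p_{0,1}(0)-h|]$$
is continuous by \eqref{mod}. It is positive for $h>0$: otherwise the martingale $\p_{0,t}(h)-\p_{0,t}(0)$ would be constant on $[0,1]$, and its bracket would give $\sigma(\cdot+h)=\sigma$ a.e. Let $T_j$ be the first zero of $X$ after time $j$. By the strong Markov property,
$$\E[\psi(H_{T_j})]=\E[1\wedge|H_{T_j+1}-H_{T_j}|]\longrightarrow0 .$$
Hence $H_\infty=0$. Applying the Markov property at $T_j$ again, it suffices to prove that $\P_{(0,h)}[T<\infty]\to1$ as $h\downarrow0$.

Let $R=4u^2+v^2$, $g=R^{1/4}$ and $q=(1-C)/2$. Then
$$\partial_u^2g=(2v^2-4u^2)R^{-7/4},\qquad|\partial_u^2g|\vee|\partial_v^2g|\le2R^{-3/4},$$
and $\partial_u^2g\le-\frac25R^{-3/4}$ for $|u|\ge v$. There are $R_0,q_0>0$ such that, on $\{R<R_0,\ v>0\}$, we have $q\le1/10$ when $|u|>v$ and $q\ge q_0$ when $|u|<v$. Put $f=g+8q_0^{-1}\sqrt v$. In both regions, $(1-q)\partial_u^2f+q\,\partial_v^2f\le0$. The pair spends no time on $\{|u|=v\}$, since $X$ and $Y$ are Brownian motions.

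Thus $f(X,Y)$ is a nonnegative supermartingale until the pair leaves $\{R<R_0,\ v>0\}$, which happens in finite time. The probability of leaving through $\{R=R_0\}$ is at most $R_0^{-1/4}$ times the initial value of $f$. This tends to $0$ with $h$. \qed

\section{$C(x,x)\le1$.}
\subsection{No gap implies uniqueness}
\begin{lemma}\label{nogap}
If $\uD_m(\kappa)=D_m(\kappa)$ for all $m$, then $C$-pairs are unique in law.
\end{lemma}
\begin{proof}
Let $(X,Y)$ be a $C$-pair started at $(x,y)$, represented as in Lemma \ref{weak}(b) in a filtration $(\cF_t)$. Let $(\cG_t)$ be the filtration of $(Y,W,Z')$. Lemma \ref{weak}(a), applied to the equation of $Y$, has two consequences.
\begin{itemize}
\item $Z$ is independent of $\cG_\infty$. Indeed, $Z$ can be regarded as an extra driving noise with zero coefficient.
\item Given $\cF_t$, the law of the future of $Y$ and of the increments of $(W,Z')$ depends only on $Y_t$. So $\cF_t$ and $\cG_\infty$ are conditionally independent given $\cG_t$.
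\end{itemize}

Let $(X^1,Z^1)$ and $(X^2,Z^2)$ be copies of $(X,Z)$, independent given $\cG_\infty$. Let $\xi$ be a bounded function of $(X^2,Z^2,Y,W,Z')$ up to time $t$. Its conditional expectation given $\cG_\infty$ and $(X^1,Z^1)$ equals $\E[\xi|\cG_\infty]$, which is $\cG_t$-measurable by the second point. So the martingales of the first copy remain martingales in the joint filtration, and likewise for the second. By the first point, $Z^1$ and $Z^2$ are independent. Hence $(X^1,X^2)$ is a $C$-pair started at $(x,x)$.

Take $m=\frac12(\delta_x+\gamma)$, with $\gamma$ Gaussian. Consider the $C$-pair with initial point of law $m$ which is $(X^1,X^2)$ when this point is $x$, and is the Wiener pair otherwise. Put $G(z)=\P[X_\zeta\le z|\cG_\infty,\zeta]$. Then
$$\Theta=\Theta^W_m-\frac14\int\E\big[(G(z)-\E[G(z)|W,\zeta])^2\big]\,m(dz).$$
But $\Theta\ge\uD_m(\kappa)=D_m(\kappa)\ge\Theta^W_m$, by Propositions \ref{dirichlet} and \ref{bounds}(a). So $X_t$ has the same conditional law given $\cG_\infty$ as given $W$, for a.e. $t$ and then for all $t$. For bounded $f$ and $g$ it follows that
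$$\E[f(X_t)g(Y_t)]=\E\big[\E[f(X_t)|W]\,\E[g(Y_t)|W]\big].$$
By Lemma \ref{weak}(a), the right side is determined by $(x,y)$. Uniqueness of the fixed time laws from every starting point implies uniqueness in law \cite[Section 6.2]{SV}.
\end{proof}

\subsection{A pair attaining the relaxed energy}
\begin{proposition}\label{relaxed}
For every $m$, there is a $C$-pair with $X_0=Y_0$ of law $m$ and $\Theta\le\uD_m(\kappa)$.
\end{proposition}
\begin{proof}
Let $k=\kappa\wedge M$ and $c=(1-k)/(1+k)$. We construct a $c$-pair with $\Theta=\uD_m(k)$. This suffices, by Lemma \ref{limit}(b), because $\uD_m(k)\le\uD_m(\kappa)$ and $c\to C$ uniformly as $M\to\infty$.

\emph{Step 1: a minimizer with $\alpha\ge0$.} Fix $\eps>0$ and set $\Psi(\alpha)=\|(\sqrt k\,|\alpha|)^\eps\|_2^2$, which is at most $\|\sqrt k\,\alpha\|_2^2$. Choose $w\in\cW$ with
\begin{equation}\label{almost}
\|w-w^0\|_A^2+\Psi(\alpha)<\uD_m(k)+\eps .
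\end{equation}
We have $\Psi(\alpha^\delta)\le\Psi(|\alpha|^\delta)$, and this tends to $\Psi(\alpha)$ as $\delta\to0$. This is clear for the $L^2$ part of $|\alpha|$, and follows from Lemma \ref{limit}(a) for the finite part. Replacing $w$ by $w^\delta$, we may assume that $w\in H^1$ and that $\alpha$ is bounded.

For $\eta>0$, put
$$h=|\alpha|+\eta,\qquad k'=\eta+\frac{\sqrt k\,(\sqrt k\,h)^{\eps\eps}}{h}.$$
The weight $k'$ is bounded between positive constants. For every $\alpha'\in L^2$, the Cauchy--Schwarz inequality gives
$$\Psi(\alpha')\le\iint(\sqrt k\,h)^\eps\,(\sqrt k\,\alpha'^2/h)^\eps\le\iint k'\alpha'^2 .$$
On the other hand,
$$\iint k'\alpha^2\le\Psi(\alpha)+M\iint\frac{\eta\,\alpha^2}{|\alpha|+\eta}+\eta\|\alpha\|_2^2,$$
and the right side tends to $\Psi(\alpha)$ as $\eta\to0$. So for small $\eta$, the minimizer $w_\eps$ of $\cD_{k'}$ on $H^1$ also satisfies \eqref{almost}. By Proposition \ref{dirichlet}, $\alpha_\eps=w_\eps+\partial_vw_\eps$ is nonnegative and its marginals are bounded by $\chi$.

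Let $\eps\to0$ along a subsequence. Then $w_\eps\to w$ weakly for $\|\cdot\|_A$, and $\alpha_\eps\to\alpha=w+\partial_vw$ narrowly. By Lemma \ref{limit}(a), $(\sqrt k\,\alpha_\eps)^\eps\to\sqrt k\,\alpha$ narrowly. By lower semicontinuity, $w$ minimizes $\cD_k$ on $\cW$. The measure $\alpha$ is nonnegative, with marginals bounded by $\chi$.

\emph{Step 2: the Euler equation.} Vary $w$ in the direction $(1-\partial_v)f$, with $f\in C_c^\infty(\RR^2)$. This gives $A\alpha+B(k\alpha)=\mu_0$, where $\mu_0=m\otimes\delta_0$. So $\mu=(1+k)\alpha$ solves \eqref{res} for $c$. It has bounded marginals, and it has mass $1$, as one sees by letting the test function tend to $1$. Varying $w$ in the direction $w$ gives
$$\uD_m(k)=\langle w^0,w^0-w\rangle_A .$$
By Proposition \ref{dirichlet}, it remains to find a $c$-pair with initial law $\mu_0$ whose law at time $\zeta$ is $\mu$.

\emph{Step 3: superposition.} As in \cite{Figalli}, set $c_\eps=(c\mu)^\eps/\mu^\eps$, with $0/0=0$. Let $T=(A-B)(A+B)^{-1}$, a Fourier multiplier whose symbol has modulus less than $1$ everywhere. Let $S$ be the contraction $f\mapsto T(c_\eps f)$ of $L^2$. Mollifying \eqref{res} gives
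$$(1+S)\mu^\eps=2(A+B)^{-1}\mu_0^\eps .$$
For $0<r<1$, let $\lambda_r$ be the law at time $\zeta$ of an $rc_\eps$-pair with initial law $\mu_0^\eps$. By \eqref{res},
$$\lambda_r^\delta+rT(c_\eps\lambda_r)^\delta=2(A+B)^{-1}(\mu_0^\eps)^\delta .$$
Since $|(c_\eps\lambda_r)^\delta|\le\lambda_r^\delta$, we get $(1-r)\|\lambda_r^\delta\|_2\le\|\mu_0^\eps\|_2$. So $\lambda_r\in L^2$ and $(1+rS)\lambda_r=(1+S)\mu^\eps$. That is,
$$\lambda_r-\mu^\eps=(1-r)(1+rS)^{-1}S\mu^\eps .$$
The operators $(1-r)(1+rS)^{-1}$ have norm at most $1$, and tend to $0$ on the range of $1+S$ as $r\to1$. This range is dense, because $\|S^*f\|_2<\|f\|_2$ for $f\neq0$. So $\lambda_r\to\mu^\eps$ in $L^2$, hence in $L^1$, as these are probability densities.

Choose $r=r(\eps)\to1$ such that $\|\lambda_r-\mu^\eps\|_1\le\eps$. By Lemma \ref{limit}(a), $\int|c_\eps-c|\,d\mu^\eps\to0$, and so $\int|rc_\eps-c|\,d\lambda_r\to0$. Lemma \ref{limit}(b) provides the required $c$-pair.
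\end{proof}

\subsection{Proof of Theorem \ref{thm:kernel}}
One implication in (i) is Lemma \ref{nogap}. Conversely, if $C$-pairs are unique in law, the pairs of Propositions \ref{bounds}(b) and \ref{relaxed} have the same $\Theta$. So $D_m(\kappa)\le\uD_m(\kappa)$.

Part (ii) follows from Proposition \ref{exist} and Lemma \ref{unique}.

For (iii), apply Theorem \ref{thm:main} to $(\sigma,\tau)$. In the representation of Lemma \ref{weak}(b), $X$ and $Y$ are then fixed functions of $(W,Z)$ and $(W,Z')$. So their joint law is unique. \qed

\section{Variable speed.}\label{sec:speed}
Here the reference measure is $dx\,dy$. Put $s=|\sigma|$, $a=s^2$ and $c=C/(s\otimes s)$. Let $X$ and $Y$ solve \eqref{sde} with the same $W$ and the same starting point.

By time change, $X$ and $Y$ have the same law. By the occupation formula, $X_\zeta$ has a bounded density. Let $\mu$ and $\mu^d$ be the laws of $(X_\zeta,Y_\zeta)$ and $(X_\zeta,X_\zeta)$, and define $\Gamma$ by \eqref{Gamma}. As before, $\Gamma$ is Lipschitz and integrable, and $2\partial_x\partial_y\Gamma=\mu^d-\mu$.

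\subsection{A determinant estimate}
\begin{lemma}\label{det}
The measure $\sqrt{1-c^2}\,\mu$ has a density in $L^2$. There is $g\in L^2$ such that, for all $\phi\in C_c^\infty(\RR^2)$,
\begin{align}
\iint\Gamma\,(\partial_y\phi-\partial_x\phi)={}&\iint g\,(\partial_x\phi+\partial_y\phi)\label{flux}\\
&+\int\big[(a(y)-C)\partial_y\phi-(a(x)-C)\partial_x\phi\big]\,d\mu .\notag
\end{align}
\end{lemma}
\begin{proof}
Set $M_0=C\mu$, $M_1=a(x)\mu$, $M_2=a(y)\mu$, $M=a(x)\mu^d$ and $N_j=M_j-M$. It\^o's formula for $(X,Y)$ and for $(X,X)$ gives
$$\partial_x^2N_1+\partial_y^2N_2+2\partial_x\partial_y(N_0+\Gamma)=0 .$$
Define two finite signed measures by
$$P(f)=\E\Big[a(X_\zeta)\int_{Y_\zeta}^{X_\zeta}f(X_\zeta,y)\,dy\Big],\qquad Q(f)=\E\Big[a(Y_\zeta)\int_{X_\zeta}^{Y_\zeta}f(x,Y_\zeta)\,dx\Big].$$
Then $\partial_yP=N_1$ and $\partial_xQ=N_2$. Taking Fourier transforms, we get $\partial_xP+\partial_yQ=-2(N_0+\Gamma)$. With $g=\frac12(\partial_xP-\partial_yQ)$, this means
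$$\partial_xP=g-N_0-\Gamma,\qquad\partial_yQ=-g-N_0-\Gamma .$$
Hence $\partial_xN_1=\partial_y(g-N_0-\Gamma)$ and $\partial_yN_2=-\partial_x(g+N_0+\Gamma)$. The difference of these two equations is \eqref{flux}, with $g$ a distribution.

The identity $\iint\partial_yP^\eps\,\partial_xQ^\eps=\iint\partial_xP^\eps\,\partial_yQ^\eps$ becomes, after expanding,
$$\iint(g^\eps)^2+M_1^\eps M_2^\eps-(M_0^\eps)^2=\iint2N_0^\eps\Gamma^\eps+(\Gamma^\eps)^2+\int M^{\eps\eps}\,|\sigma(x)-\sigma(y)|^2d\mu .$$
The first two terms on the right are bounded. The function $M^{\eps\eps}$ is at most $\Lambda/\eps$ and vanishes for $|x-y|>4\eps$. By the occupation formula and Tanaka's formula,
$$\int_{|x-y|\le4\eps}|\sigma(x)-\sigma(y)|^2d\mu=\frac12\E\int_0^\zeta1_{\{|X-Y|\le4\eps\}}\,d\langle X-Y\rangle\le4\eps\,\E|X_\zeta-Y_\zeta| .$$
So the right side is bounded uniformly in $\eps$. Finally, $\sqrt{\det}$ is concave and homogeneous on nonnegative $2\times2$ matrices. Therefore
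$$M_1^\eps M_2^\eps-(M_0^\eps)^2\ge\big((s(x)s(y)\sqrt{1-c^2}\,\mu)^\eps\big)^2,$$
and both $L^2$ bounds follow.
\end{proof}

\subsection{Proof of Theorem \ref{thm:speed}}
Let $\ell(x,y)=\int_x^ydz/s(z)$. Let $\eta\in C^\infty_c(\RR^2)$ be nonnegative. Let $f$ be smooth and nondecreasing, equal to $0$ on $]-\infty,0]$ and to $1$ on $[\eps,\infty[$. Identity \eqref{flux} holds for $\phi=\eta f(\ell)$. To see this, approximate $1/s$ boundedly and a.e. by smooth functions, and use that $\mu$ has absolutely continuous marginals.

The terms on the right of \eqref{flux} which contain $f'$ are
\begin{equation}\label{bad}
\iint g\,\eta f'(\ell)\Big(\frac1{s(y)}-\frac1{s(x)}\Big)+\int\eta f'(\ell)\,(s(x)+s(y))(1-c)\,d\mu .
\end{equation}
We have $|\sigma(x)-\sigma(y)|^2=(s(x)-s(y))^2+2s(x)s(y)(1-c)$. For small $\eps$, $1+c\ge\delta$ wherever $f'(\ell)\ne0$, so $1-c\le\Lambda|\sigma(x)-\sigma(y)|\sqrt{1-c^2}$ there. By Lemma \ref{det}, the square of \eqref{bad} is at most
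$$\Lambda\iint\eta^2f'(\ell)^2|\sigma(x)-\sigma(y)|^2\le\Lambda\int f'(h)^2\int_{-R}^R|\sigma(T_hx)-\sigma(x)|^2dx\,dh .$$
Here $R$ depends on $\eta$, and $T_h$ is defined by $\ell(x,T_hx)=h$. The maps $T_h$ are uniformly bi-Lipschitz, and $0\le T_hx-x\le\Lambda h$. Compare both $\sigma(x)$ and $\sigma(T_hx)$ with $\sigma(x+r)$, and average over $r\in[0,h]$. This bounds the inner integral by $\Lambda\,\omega_{R+1}(\Lambda h)$ for small $h$.

By hypothesis, for each $\eps$ we can choose $f$ with $\int f'(h)^2\omega_{R+1}(\Lambda h)\,dh\le\eps$, as in the proof of Corollary \ref{cor}(b). Then \eqref{bad} tends to $0$ with $\eps$, and $f(\ell)\to1_{\{x<y\}}$. Write the left side of \eqref{flux} as $-\iint\phi\,(\partial_y\Gamma-\partial_x\Gamma)$, pass to the limit, and integrate by parts on $\{x<y\}$. We obtain
$$2\int\eta(x,x)\Gamma(x,x)\,dx\le\Lambda\Big(\iint|g|\,|\nabla\eta|+\|\nabla\eta\|_\infty\Big),$$
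with $\Lambda$ independent of $\eta$.

Take $\eta=\eta_1(\cdot/L)$, with $\eta_1=1$ near the origin, and let $L\to\infty$. The norm $\|\nabla\eta\|_2$ stays constant while the support of $\nabla\eta$ leaves every compact set. So the right side tends to $0$. Hence
$$\E[(Y_\zeta-X_\zeta)^+]=2\int\Gamma(x,x)\,dx=0 .$$
By symmetry $X_\zeta=Y_\zeta$ a.s., and by continuity $X=Y$. \qed

\begin{thebibliography}{99}
\bibitem{Barlow} M.T. Barlow. One dimensional stochastic differential equations with no strong solution. \emph{J. London Math. Soc.} 26 (1982), 335--347.
\bibitem{BBO} M. Benabdallah, S. Bouhadou and Y. Ouknine. On semimartingale local time inequalities and applications in SDE's. arXiv:1108.4003.
\bibitem{CJ} N. Champagnat and P.-E. Jabin. Strong solutions to stochastic differential equations with rough coefficients. \emph{Ann. Probab.} 46 (2018), 1498--1541.
\bibitem{Cherny} A.S. Cherny. On the uniqueness in law and the pathwise uniqueness for stochastic differential equations. \emph{Theory Probab. Appl.} 46 (2002), 406--419.
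\bibitem{DZ} G. Da Prato and J. Zabczyk. \emph{Stochastic equations in infinite dimensions}. Cambridge Univ. Press, 1992.
\bibitem{ES} H.J. Engelbert and W. Schmidt. Strong Markov continuous local martingales and solutions of one-dimensional stochastic differential equations III. \emph{Math. Nachr.} 151 (1991), 149--197.
\bibitem{FIKP} E.R. Fernholz, T. Ichiba, I. Karatzas and V. Prokaj. Planar diffusions with rank-based characteristics and perturbed Tanaka equations. \emph{Probab. Theory Related Fields} 156 (2013), 343--374.
\bibitem{Figalli} A. Figalli. Existence and uniqueness of martingale solutions for SDEs with rough or degenerate coefficients. \emph{J. Funct. Anal.} 254 (2008), 109--153.
\bibitem{GT} D. Gilbarg and N.S. Trudinger. \emph{Elliptic partial differential equations of second order}. Springer, 1983.
\bibitem{HR} H. Hajri and O. Raimond. Stochastic flows and an interface SDE on metric graphs. \emph{Stochastic Process. Appl.} 126 (2016), 33--65.
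\bibitem{Krylov} N.V. Krylov. \emph{Controlled diffusion processes}. Springer, 1980.
\bibitem{Kunita} H. Kunita. \emph{Stochastic flows and stochastic differential equations}. Cambridge Univ. Press, 1990.
\bibitem{LeGall} J.-F. Le Gall. Applications du temps local aux \'equations diff\'erentielles stochastiques unidimensionnelles. \emph{S\'em. Probab. XVII}, Lecture Notes in Math. 986 (1983), 15--31.
\bibitem{LJR02} Y. Le Jan and O. Raimond. Integration of Brownian vector fields. \emph{Ann. Probab.} 30 (2002), 826--873.
\bibitem{LJR04} Y. Le Jan and O. Raimond. Flows, coalescence and noise. \emph{Ann. Probab.} 32 (2004), 1247--1315.
\bibitem{LJR06} Y. Le Jan and O. Raimond. Flows associated to Tanaka's SDE. \emph{ALEA} 1 (2006), 21--34.
\bibitem{LJR14} Y. Le Jan and O. Raimond. Three examples of Brownian flows on $\RR$. arXiv:1111.1846.
\bibitem{Nakao} S. Nakao. On the pathwise uniqueness of solutions of one-dimensional stochastic differential equations. \emph{Osaka J. Math.} 9 (1972), 513--518.
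\bibitem{Prokaj} V. Prokaj. The solution of the perturbed Tanaka-equation is pathwise unique. \emph{Ann. Probab.} 41 (2013), 2376--2400.
\bibitem{Serre} D. Serre. Divergence-free positive symmetric tensors and fluid dynamics. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 35 (2018), 1209--1234.
\bibitem{SV} D.W. Stroock and S.R.S. Varadhan. \emph{Multidimensional diffusion processes}. Springer, 1979.
\bibitem{Ver} A.Yu. Veretennikov. On criteria for the existence of the strong solution of the stochastic equation. \emph{Theory Probab. Appl.} 27 (1983), 441--449.
\bibitem{VK} A.Yu. Veretennikov and N.V. Krylov. On explicit formulas for solutions of stochastic equations. \emph{Math. USSR Sb.} 29 (1976), 239--256.
\bibitem{Warren} J. Warren. Splitting: Tanaka's SDE revisited. arXiv:math/9911115.
\bibitem{YW} T. Yamada and S. Watanabe. On the uniqueness of solutions of stochastic differential equations. \emph{J. Math. Kyoto Univ.} 11 (1971), 155--167.
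\bibitem{Zhikov} V.V. Zhikov. Weighted Sobolev spaces. \emph{Sb. Math.} 189 (1998), 1139--1170.
\end{thebibliography}

\end{document}
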